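# The sharp Kakeya maximal inequality in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Kakeya maximal operator on $L^n(\mathbb R^n)$ has norm comparable to $(\log 1/\delta)^{(n-1)/n}$ for every $n\ge2$. We deduce the optimal lower bound for neighbourhoods of Besicovitch sets, an exact criterion for their Hausdorff measures, and the Drury–Christ conjecture for the X-ray transform. We also prove the sharp maximal inequality over every non-archimedean local field.

## 1. Introduction

Throughout, $n\ge 2$, $0<\delta\le 1/2$ and $L=\log(1/\delta)$. Implicit constants depend only on $n$ and on parameters fixed in the statement, never on $\delta$. Write $N_\delta(E)$ for the $\delta$-neighbourhood of $E$. A *$\delta$-tube* is the $\delta$-neighbourhood of a unit segment. A *Besicovitch set* is a subset of $\mathbb R^n$ containing a unit segment in every direction. For $w\in S^{n-1}$ and $b\in w^\perp$, put
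$$K_\delta f(w)=\sup_{T\parallel w}\frac1{|T|}\int_T|f|,\qquad Xf(w,b)=\int_{\mathbb R}f(b+sw)\,ds,$$
where $T$ ranges over $\delta$-tubes.

### Previous results

**The maximal function.** Córdoba [Co] proved $\|K_\delta\|_{2\to2}\lesssim L^{1/2}$ in the plane. Wang and Zahl [WZ] proved the Kakeya set conjecture in $\mathbb R^3$. Preprints of OpenAI prove $\|K_\delta\|_{n\to n}\le C_\varepsilon\delta^{-\varepsilon}$ for $n=3$ [O1] and announce the local smoothing conjecture in all dimensions [O2], which implies that bound for all $n$.

**Volume.** Keich [Ke] for $n=2$, and Fernández-Delgado–de la Salle [FS] and Altaf [Alt] for all $n$, constructed Besicovitch sets with $|N_\delta(E)|\lesssim L^{1-n}$. For $n\ge3$ this was conjectured to be optimal; see [FS].

**Hausdorff measure.** In the plane, Keich placed the critical gauge between $r^2\log\frac1r$ and $r^2\log\frac1r\,(\log\log\frac1r)^{2+\varepsilon}$. Whether iterated logarithms are needed was left open; see [CYZ].

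**The X-ray transform.** Drury [Dr] and Christ [Ch] proved Theorem 3 below for $p\le(n+1)/2$, and it was conjectured for all $p<n$. The case $n=2$ is due to Oberlin and Stein [OS]. Estimates for larger $p$, such as those in [Wo, ŁT], lose derivatives.

**Local fields.** Arsovski [Ar] proved the Kakeya conjecture over $\mathbb Q_p$, and Salvatore [Sa] proved it over $\mathbb F_q((t))$. At scale $\delta=q^{-k}$, Salvatore obtained $\|K_\delta\|_{n\to n}^n\lesssim k^{n+2}$. Dhar's work [Dh] gives $k^n$ over $\mathbb Q_p$.

### New results

**Theorem 1.** $\|K_\delta\|_{L^n(\mathbb R^n)\to L^n(S^{n-1})}\asymp L^{(n-1)/n}$.

**Theorem 2.** (a) Every Besicovitch set satisfies $|N_\delta(E)|\gtrsim L^{1-n}$, and this is optimal.

(b) Let $a:[0,\infty)\to(0,\infty)$ be nondecreasing with $a(2t)\lesssim a(t)$, and let $\varphi(r)=r^na(\log_2\frac1r)$. If
$$\sum_{k\ge1}a(k)^{-1/(n-1)}<\infty,$$
then every Besicovitch set has infinite Hausdorff measure $\mathcal H^\varphi$. If the series diverges, some compact Besicovitch set has $\mathcal H^\varphi$-measure zero.

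**Theorem 3.** Let $1\le p<n$, $q=(n-1)p'$ and $\frac np-\frac{n-1}r=1$. Then
$$\big\|\,\|Xf(w,\cdot)\|_{L^r(w^\perp)}\big\|_{L^q(S^{n-1})}\lesssim\|f\|_p .$$
Hence, by Hölder's inequality, $\|K_\delta f\|_q\lesssim\delta^{1-n/p}\|f\|_p$, with no further loss.

For the last result, let $\mathcal O$ be the ring of integers of a non-archimedean local field, with uniformizer $\pi$ and residue field $\mathbb F_q$. Let $\delta=q^{-k}$. For primitive $w\in\mathcal O^n$, define $K_\delta f(w)$ using the tubes $b+\mathcal Ow+\pi^k\mathcal O^n$ in $\mathcal O^n$.

**Theorem 4.** In this setting $\|K_\delta\|_{L^n\to L^n}\asymp k^{(n-1)/n}$. The least density of a subset of $(\mathcal O/\pi^k)^n$ containing a line in every direction is $\asymp k^{1-n}$.

The upper bound in Theorem 1, the lower bound in Theorem 2(a), and Theorems 3 and 4 are new for $n\ge3$. Theorem 2(b) is new even in the plane, where the critical power of $\log\log\frac1r$ turns out to be $1$.

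### Method and credit

In the arguments of Arsovski and Salvatore, the valuation of the auxiliary polynomial along a line behaves like a potential with kernel $1/|s|$. This is the Newtonian kernel of $\mathbb R^3$. We therefore replace each real coordinate by a point of $\mathbb R^3$, and the polynomial by a quaternionic plurisubharmonic function. A bound on Monge–Ampère mass replaces the dimension count.

Quaternionic Monge–Ampère potentials already appear in [O2], as reported in [MZ] (see also [Wa]), and I claim no priority for their use in this subject. I know [O2] only through secondary accounts and have not determined what quantitative bounds its proof might yield. Nothing here depends on it.

The algebra in §2 is Alesker's [Al]. Section 3 adapts the envelope method of Bedford and Taylor [BT] and an inequality of Błocki [Bl]. We prove what we need from these sources. The sharp exponent comes from the obstacle and test functions in §4.

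## 2. A determinant on $\mathbb R^{3n}$

Give $\mathbb C^{2n}$ an orthonormal basis $a_1,b_1,\dots,a_n,b_n$. Let $J$ be the antilinear isometry with $Ja_j=b_j$ and $Jb_j=-a_j$. Then $J^2=-1$ and $J\xi\perp\xi$. So every $J$-invariant complex subspace has an orthonormal basis of the form $\xi_1,J\xi_1,\xi_2,J\xi_2,\dots$, and has even dimension.

Let $\mathbf H$ be the real vector space of Hermitian operators commuting with $J$. It contains
$$P(\xi)=\xi\xi^*+(J\xi)(J\xi)^*,$$
which is $|\xi|^2$ times the orthogonal projection onto $\operatorname{span}(\xi,J\xi)$. Every $A\in\mathbf H$ has the form $\sum_{j=1}^n\lambda_jP(\xi_j)$ with $\xi_1,J\xi_1,\dots,\xi_n,J\xi_n$ orthonormal. We call $\lambda_1,\dots,\lambda_n$ its eigenvalues.

Put $\omega(A)=\frac12\sum_k Ae_k\wedge Je_k\in\Lambda^2\mathbb C^{2n}$, where $(e_k)$ is an orthonormal basis. This does not depend on the basis, because $A$ is linear and $J$ is antilinear. In particular $\omega(P(\xi))=\xi\wedge J\xi$. Define a symmetric multilinear form $D$ on $\mathbf H$ by
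$$\omega(A_1)\wedge\dots\wedge\omega(A_n)=n!\,D(A_1,\dots,A_n)\;a_1\wedge b_1\wedge\dots\wedge a_n\wedge b_n ,$$
and write $\operatorname{Det}A=D(A,\dots,A)$.

We have $n!\,D(P(\xi_1),\dots,P(\xi_n))=\det M$, where $Ma_j=\xi_j$ and $Mb_j=J\xi_j$. Since $M$ commutes with $J$, its non-real eigenvalues occur in conjugate pairs and its real eigenvalues have even multiplicity. Thus $\det M\ge0$, and $\det M=1$ if $M$ is unitary. It follows that $D$ is real and:

* $D(A_1,\dots,A_n)\ge0$ whenever all $A_j\ge0$;
* $0\le A\le B$ implies $\operatorname{Det}A\le\operatorname{Det}B$;
* $\operatorname{Det}A=\lambda_1\cdots\lambda_n$, and $D(P(a_1),\dots,P(a_n))=1/n!$.

We work on the real subspace
$$Y=\Big\{y=\sum_j(x_ja_j+z_jb_j):\ x\in\mathbb R^n,\ z\in\mathbb C^n\Big\}\cong\mathbb R^{3n}.$$
Write $y=(x,z)$ and $y_j=(x_j,z_j)\in\mathbb R\times\mathbb C=\mathbb R^3$. Since $P$ is a real quadratic map, there is a unique linear map from real symmetric matrices on $Y$ to $\mathbf H$ sending $\xi\otimes\xi$ to $P(\xi)$. It preserves positive semidefiniteness. Let $Qu$ be the image of the Hessian $\nabla^2u$ under this map.

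**Lemma 5.** For smooth real functions on $Y$:

1. $\operatorname{tr}Qu=2\Delta u$, and $Q(\theta\circ u)=\theta'(u)\,Qu+\theta''(u)P(\nabla u)$.
2. If $u(y)=V(y_j)$, then $Qu=\Delta V(y_j)\,P(a_j)$.
3. If $Qu\ge0$, then $(s,\zeta)\mapsto u(x+sw,z+\zeta w)$ is subharmonic on $\mathbb R\times\mathbb C$ for all $w\in S^{n-1}$ and $(x,z)\in Y$.
4. If $g$ has compact support, then
$$\int g\,D(Qv,Qu_2,\dots,Qu_n)=\int v\,D(Qg,Qu_2,\dots,Qu_n).$$

*Proof.* Parts 1 and 2 follow from the description of $P(\xi)$ and the chain rule.

For part 3, let $e=\sum w_ja_j$. For $\xi=(x,z)$ we have
$$\langle P(\xi)e,e\rangle=\Big(\sum x_jw_j\Big)^2+\Big|\sum z_jw_j\Big|^2.$$
This is the squared length of the projection of $\xi$ onto the real 3-plane $\{(sw,\zeta w)\}$. So $\langle Qu\,e,e\rangle$ is the Laplacian of $u$ along that plane.

For part 4, take a real orthonormal basis $(\epsilon_\alpha)$ of $Y$. Then $\omega(Qu)=\sum u_{\alpha\beta}\,\epsilon_\alpha\wedge J\epsilon_\beta$. Hence $D(Qv,Qu_2,\dots,Qu_n)=\sum A^{\alpha\beta}v_{\alpha\beta}$, where $n!A^{\alpha\beta}$ is the coefficient of the top-degree form
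$$\epsilon_\alpha\wedge J\epsilon_\beta\wedge\omega(Qu_2)\wedge\dots\wedge\omega(Qu_n).$$
Symmetry of third derivatives gives $\sum_\alpha\epsilon_\alpha\wedge\partial_\alpha\omega(Qu)=0$ and $\sum_\beta J\epsilon_\beta\wedge\partial_\beta\omega(Qu)=0$. Therefore $\sum_\alpha\partial_\alpha A^{\alpha\beta}=0$ and $\sum_\beta\partial_\beta A^{\alpha\beta}=0$. Now integrate by parts twice. ∎

Part 2 gives $Q|y|^2=6I$ and $Q|z|^2=4I$. By part 1,
$$Q\big(-(1+|y|^2)^{-1/2}\big)=3(1+|y|^2)^{-3/2}\Big(I-\frac{P(y)}{1+|y|^2}\Big)\ge0. \tag{1}$$
Similarly, for $\rho=(|z|^2+\delta^2)^{1/2}$,
$$Q\log\rho=\frac2{\rho^2}\Big(I-\frac{P((0,z))}{\rho^2}\Big)\ge0. \tag{2}$$
The eigenvalues in (2) are $2\rho^{-2}$, repeated $n-1$ times, and $2\delta^2\rho^{-4}$.

## 3. An obstacle inequality

Call a continuous function $u$ on $Y$ *psh* if $Qu\ge0$ in the sense of distributions. This is a local property. It is preserved by translations, adding constants, nonnegative linear combinations, mollification and locally uniform limits. By mollification, Lemma 5(3) holds for all psh functions.

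The maximum of two psh functions is psh. Indeed, for smooth $u,v$, the Hessian of $k^{-1}\log(e^{ku}+e^{kv})$ is a convex combination of their Hessians plus a positive semidefinite matrix. Let $k\to\infty$.

**Proposition 6.** Let $h\in C_c^\infty(Y)$ with $h\le0$. There is a psh function $U\le h$, tending to $0$ at infinity, such that for all smooth bounded psh functions $v_1,\dots,v_n\le0$,
$$\int(-U)^nD(Qv_1,\dots,Qv_n)\le n!\prod_{j<n}\|v_j\|_\infty\int_{\{Qh\ge0\}}(-v_n)\operatorname{Det}Qh .$$

*Proof.* **The envelope.** Let $\mathcal F$ be the family of psh functions $u\le h$, and let $U=\sup\mathcal F$. By (1), $-C(1+|y|^2)^{-1/2}\in\mathcal F$ for large $C$. So $U\to0$ at infinity.

If $u\in\mathcal F$ and $c\in Y$, then $u(\cdot+c)-\|\nabla h\|_\infty|c|\in\mathcal F$. Hence $U$ is Lipschitz. Since $\mathcal F$ is closed under finite maxima, compactness shows that $U$ is a locally uniform limit of members of $\mathcal F$. Thus $U\in\mathcal F$.

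With $M=\|\nabla^2h\|_\infty$, the function $\frac12\big(U(\cdot+c)+U(\cdot-c)-M|c|^2\big)$ belongs to $\mathcal F$, so it is at most $U$. Therefore $\nabla^2U\le MI$ as distributions. Also $\Delta U\ge0$. It follows that $\nabla^2U\in L^\infty$. By Rademacher's theorem, at almost every point $y_0$ the function $U$ has a second-order Taylor polynomial $T$, and $QU(y_0)\ge0$.

If $U(y_0)=h(y_0)$, then $\nabla^2U(y_0)\le\nabla^2h(y_0)$. So $0\le QU\le Qh$ at $y_0$.

If $U(y_0)<h(y_0)$, we claim that $\operatorname{Det}QU(y_0)=0$. Otherwise $QU(y_0)$ is positive definite, and
$$T'=T+\varepsilon\big(r^2/2-|y-y_0|^2\big)$$
is psh for some $\varepsilon>0$ independent of $r$. For small $r$ we have $T'<h$ on $B(y_0,r)$ and $T'<U$ near its boundary. Replacing $U$ by $\max(U,T')$ on this ball gives a member of $\mathcal F$ exceeding $U$ at $y_0$, a contradiction. Thus
$$\operatorname{Det}QU\le 1_{\{Qh\ge0\}}\operatorname{Det}Qh\quad\text{a.e.} \tag{3}$$

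**Integration by parts.** Let $\theta$ be smooth and convex, with $0\le\theta'\le1$, and vanishing on $(-\infty,\varepsilon]$ for some $\varepsilon>0$. Let $u$ be a mollification of $U$ at a scale at most $1$, and put $g=\theta(-u)$. Then $g$ is supported in a compact set $Z$ independent of that scale. Since $\theta^k$ is convex, Lemma 5(1) gives
$$Q(g^k)\ge-kg^{k-1}Qu\qquad(k\ge1). \tag{4}$$
For $1\le k\le n$ put
$$I_k=\int g^k\,D(Qu,\dots,Qu,Qv_1,\dots,Qv_{k-1},Qv_n),$$
with $n-k$ copies of $Qu$. For $k\ge2$, exchange $g^k$ and $v_{k-1}$ using Lemma 5(4). Then (4), the positivity of $D$ and $v_{k-1}\le0$ give $I_k\le k\|v_{k-1}\|_\infty I_{k-1}$. Exchanging $g$ and $v_n$ in the same way gives $I_1\le\int_Z(-v_n)\operatorname{Det}Qu$.

Combine these inequalities and let the mollification scale tend to $0$. Then $\nabla^2u\to\nabla^2U$ boundedly and almost everywhere, so we can apply (3). Finally let $\theta(t)\to\max(t,0)$ and use Fatou's lemma. ∎

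## 4. The upper bound in Theorem 1

Let $F^\delta(x)$ denote the average of $F$ over $B(x,\delta)$.

**Proposition 7.** Fix $R\ge2$. Let $0\le F\in L^n(\mathbb R^n)$ be supported in $\{|x|\le R,\ |x_n|\ge1/R\}$. If $\delta$ is small in terms of $n$ and $R$, then
$$\int_{x'\in\mathbb R^{n-1},\,|x'|\le R}\Big(\sup_{\ell\ni(x',0)}\int_\ell F^\delta\Big)^ndx'\lesssim L^{n-1}\|F\|_n^n ,$$
where $\ell$ ranges over lines.

*Proof.* Convolving $F$ with a smooth bump supported in $B(0,2\delta)$ gives a smooth $f\ge F^\delta$ with
$$f+\delta|\nabla f|+\delta^2|\nabla^2f|\lesssim g:=F^{2\delta}.$$
Both $f$ and $g$ are supported in $\{|x|\le R+1,\ |x_n|\ge1/(2R)\}$.

**Step 1: the obstacle.** Let $0\le\chi\le1$ be smooth on $\mathbb C^n$, supported in the unit ball and equal to $1$ on the ball of radius $1/2$. Put
$$\tilde z=z/\delta,\qquad\rho=(|\tilde z|^2+\delta^2)^{1/2},\qquad h(x,z)=f(x)\,\chi(\tilde z)\log(\rho/2).$$
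Then $h\le0$, and for small $\delta$,
$$-h(x,z)\ge\tfrac12Lf(x)\qquad\text{when }|z|\le(n+1)\delta^2. \tag{5}$$

On $|\tilde z|\le1$ we have $|\log(\rho/2)|+|\nabla_{\tilde z}\log\rho|\lesssim1/\rho$. So every term of $\nabla^2h$ is $O(g\delta^{-2}/\rho)$, except the term in which both derivatives fall on $\log\rho$. Let $B\ge0$ be the matrix (2) evaluated at $\tilde z$. Then
$$Qh\le Cg\,\delta^{-2}\,(B+\rho^{-1}I).$$
Where $Qh\ge0$, monotonicity of $\operatorname{Det}$ gives
$$\operatorname{Det}Qh\lesssim g^n\delta^{-2n}\big(\delta^2\rho^{-2n-2}+\rho^{1-2n}\big).$$
The bracket has integral $O(1)$ over $\{|\tilde z|\le1\}\subset\mathbb R^{2n}$, and $dz=\delta^{2n}d\tilde z$. Therefore
$$\int_{\{Qh\ge0\}}\operatorname{Det}Qh\lesssim\|g\|_n^n\le\|F\|_n^n. \tag{6}$$
Let $U$ be given by Proposition 6.

**Step 2: test functions.** Put $\eta=\delta^2$. On $\mathbb R\times\mathbb C$ let
$$\mu(s,\zeta)=\chi_1(s)\,\eta^{-2}\chi_2(\zeta/\eta).$$
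Here $\chi_1,\chi_2\ge0$ are smooth and compactly supported, $\chi_1=1$ on $[-3R,3R]$, and $\chi_2$ has integral $1$ and support in the unit disc. Let $V=-\mu*(4\pi|\cdot|)^{-1}$, so that $\Delta V=\mu$.

For $p=(s_0,\zeta_0)$, the average of $|(s,\zeta)-p|^{-1}$ over $|\zeta|\le\eta$ is $\lesssim(\eta+|s-s_0|)^{-1}$. Integrating in $s$ gives $|V|\lesssim L$. Since $\mu$ has bounded mass and support, it follows that
$$0\le-V(p)\lesssim\frac L{1+|p|}. \tag{7}$$

Take $v_j=V(y_j)$ for $j<n$. Take $v_n=-(m*(4\pi|\cdot|)^{-1})(y_n)$, where $m$ is a smooth probability density on $\mathbb R^3$ supported very near $0$. On the support of $h$ we have $|y_n|\ge1/(2R)$, so $-v_n\lesssim1$ there. By Lemma 5(2),
$$n!\,D(Qv_1,\dots,Qv_n)=m(y_n)\prod_{j<n}\mu(y_j).$$
Apply Proposition 6 with (6) and (7), and let $m$ tend to the Dirac mass. This gives
$$\int\big(-U(y_1,\dots,y_{n-1},0)\big)^n\prod_{j<n}\mu(y_j)\,dy_j\lesssim L^{n-1}\|F\|_n^n. \tag{8}$$

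**Step 3: $-U$ dominates line integrals.** Let $x=(x',0)$ with $|x'|\le R$, let $|z|\le n\eta$, and let $w\in S^{n-1}$. The function
$$u(s,\zeta)=-U(x+sw,z+\zeta w)$$
is nonnegative and superharmonic on $\mathbb R^3$, and tends to $0$ at infinity. By the Riesz decomposition theorem, $u=\nu*|\cdot|^{-1}$ for a measure $\nu\ge0$. Using $U\le h$ and (5), then (7), we get
$$\frac L2\int f(x+sw)\,ds\le\int u\,\mu=4\pi\int(-V)\,d\nu\lesssim L\int\frac{d\nu(p)}{|p|}=L\,u(0).$$
The factors $L$ cancel, so $\sup_{\ell\ni x}\int_\ell f\lesssim-U(x,z)$. Insert this into (8) and integrate out $z$. ∎

We pass to $K_\delta$ by the usual projective transformation (cf. [Ta]). We may assume that $\delta$ is small. By rotation it suffices to treat directions parallel to $(\theta,1)$ with $\theta\in\mathbb R^{n-1}$, $|\theta|\le1$.

A tube meets $O(1)$ cubes $c$ of the unit grid, so $(K_\delta G)^n\lesssim\sum_c(K_\delta(G1_c))^n$. By translation, we may therefore assume that $G\ge0$ is supported in $[0,1]^{n-1}\times[1,2]$.

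The involution $\Phi(x',t)=(x'/t,1/t)$ is bi-Lipschitz near this cube. It maps the line $\{(b+t\theta,t)\}$ into the line $\ell=\{(\theta+\tau b,\tau)\}$, which passes through $(\theta,0)$. Put $F=G\circ\Phi$. For a tube $T$ along the first line,
$$\frac1{|T|}\int_TG\lesssim\delta^{1-n}\int_{N_{C\delta}(\ell)}F\lesssim\int_\ell F^{2C\delta}.$$
Since $\|F\|_n\asymp\|G\|_n$, Proposition 7 gives the upper bound in Theorem 1.

## 5. Besicovitch sets

We use a digit construction in the style of Sawyer [Saw] and Keich. Given $t_1,t_2,\dots\in[0,1]$, put
$$\Gamma(t)=\Big\{\sum_{j\ge1}\epsilon_j2^{-j}(t-t_j):\epsilon_j\in\{0,1\}\Big\},\qquad E^*=\{(x',t):0\le t\le1,\ x'\in\Gamma(t)^{n-1}\}.$$
This compact set contains a unit segment parallel to $(\theta,1)$ for each $\theta\in[0,1]^{n-1}$. So a union of $O(1)$ rotated copies is a Besicovitch set.

**Covering fact.** *If $|t_{j+1}-t_j|\le\gamma$ for all $j\ge m$, then $E^*\cap\{|t-t_m|\le\gamma\}$ is covered by $O(2^{mn})$ balls of radius $2^{-m}\gamma$.*

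Indeed, the terms with $j>m$ contribute at most $\sum_{j>m}2^{-j}(j-m+1)\gamma=3\cdot2^{-m}\gamma$ to each coordinate. The first $m$ digits determine $2^{m(n-1)}$ segments of length $O(\gamma)$, and each needs $O(2^m)$ balls.

**Proof of Theorem 2(a) and the lower bound in Theorem 1.** If $E$ is a Besicovitch set, then $K_\delta1_{N_\delta(E)}\equiv1$. Hence
$$1\lesssim\|K_\delta\|_{n\to n}^n\,|N_\delta(E)|. \tag{9}$$
By §4, $|N_\delta(E)|\gtrsim L^{1-n}$.

Conversely, let $k\asymp L$ be the largest integer with $2^{-k}/k\ge\delta$. Take $t_j=\min(j/k,1)$ and $\gamma=1/k$. The covering fact for $m=1,\dots,k$ gives $|N_\delta(E^*)|\lesssim k\cdot k^{-n}$. This proves optimality in (a), and (9) completes the proof of Theorem 1. ∎

**Proof of Theorem 2(b).** We compute $\mathcal H^\varphi$ using radii of covering balls, which changes it by at most a constant factor. Put $\beta_k=a(k)^{-1/(n-1)}$.

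Suppose $\sum\beta_k<\infty$, so that $\sum_j2^j\beta_{2^j}<\infty$. Cover a Besicovitch set by balls of radii at most $2^{-2^{j_0}}$. For $j\ge j_0$, consider the balls with radii in $(\delta_j,2^{-2^j}]$, where $\delta_j=2^{-2^{j+1}}$. Let $\sigma_j$ be the sum of $\varphi$ over their radii, and let $G_j$ be the union of their doubles. Then $|G_j|\lesssim\sigma_j/a(2^j)$.

Since a unit segment in each direction is covered, $\sum_jK_{\delta_j}1_{G_j}\gtrsim1$ everywhere. Theorem 1 and Hölder's inequality give
$$1\lesssim\sum_{j\ge j_0}(2^j\beta_{2^j})^{\frac{n-1}n}\sigma_j^{\frac1n}\le\Big(\sum_{j\ge j_0}2^j\beta_{2^j}\Big)^{\frac{n-1}n}\Big(\sum_j\sigma_j\Big)^{\frac1n}.$$
Letting $j_0\to\infty$ shows that the measure is infinite.

Now suppose $\sum\beta_k=\infty$. Put $B_m=\beta_1+\dots+\beta_m$ and $\gamma_m=\beta_m/B_m$, a nonincreasing sequence. By the Abel–Dini theorem,
$$\sum\gamma_m=\infty,\qquad\sum\gamma_m^na(m)=\sum\beta_mB_m^{-n}<\infty.$$
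Take $t_m=\operatorname{dist}(\gamma_1+\dots+\gamma_m,2\mathbb Z)$. Every $t\in[0,1]$ satisfies $|t-t_m|\le\gamma_m$ for infinitely many $m$.

The doubling condition gives $\gamma_m\gtrsim m^{-C}$, and hence $a(m+\log_2(1/\gamma_m))\lesssim a(m)$. So the cover supplied by the covering fact for $(m,\gamma_m)$ has $\varphi$-sum $O(\gamma_m^na(m))$. The covers with $m\ge m_0$ together cover $E^*$. Letting $m_0\to\infty$ gives $\mathcal H^\varphi(E^*)=0$. ∎

## 6. The X-ray transform

For $v\in\mathbb R^n\setminus\{0\}$ and a Borel set $E$ with $0<|E|<\infty$, write
$$X_vf(x)=\int f(x+sv)\,ds,\qquad E_v=\{x\in E:X_v1_E(x)\ge1\}.$$
These definitions commute with invertible linear maps. The main step is the following estimate, which involves no scale.

**Proposition 8.** For $A\ge2$ and $\varepsilon>0$, the set $S=\{v:|E_v|\ge|E|/A\}$ satisfies $|S|\le C_{n,\varepsilon}A^\varepsilon|E|$.

We first treat vectors in a fixed ball.

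**Lemma 9.** There are $C,C_1>1$, depending only on $n$, with the following property. Let $G\subset E$ be Borel sets with $|E|=1$, and let $\rho\ge2$. Then there is $G'\subset G$ such that:

(a) $X_v1_{G'}\le1/\rho$ everywhere whenever $|v|\ge\rho^{C_1}$;

(b) the set $W$ of $v$ with $|v|\le\rho$ and $|\{x\in E:X_v1_G(x)\ge\frac12\}|\ge1/\rho$ satisfies
$$|W|\le C(\log\rho)^{n-1}|G'|+1/\rho.$$

*Proof.* Let $N=\rho^{C_0}$, with $C_0$ large in terms of $n$. Let $G'$ be the part of $G$ in those unit grid cubes $c$ with $|G\cap c|\ge N^{-2n}$. There are at most $N^{2n}$ such cubes. So $X_v1_{G'}\le\sqrt n\,N^{2n}/|v|$, which gives (a).

Choose a smooth $\chi$ with $1_{[-1,1]}\le\chi\le1_{[-2,2]}$, and set $T_vf(x)=\int f(x+sv)\chi(s|v|/N)\,ds$. For $w=v/|v|$ we have $T_v=|v|^{-1}T_w$. Let $\delta=N^{-3}$ and $f=(1_{G'})^\delta$. Then $X_v1_G\le T_vf+\mathcal E_v$, where
$$\mathcal E_v(x)=\int_{|sv|>N}1_G(x+sv)\,ds+\int_{|sv|\le N}1_{G\setminus G'}(x+sv)\,ds+|T_v(1_{G'}-f)(x)|.$$
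We claim that
$$\int_{|v|\le\rho}\int_E\mathcal E_v(x)\,dx\,dv\lesssim\rho^{n-1}/N. \tag{10}$$

For $H\ge0$, a change of variables gives
$$\int_{|v|\le\rho}\int H(sv)\,ds\,dv=\frac{2\rho^{n-1}}{n-1}\int H(y)|y|^{1-n}dy.$$
So the first term of $\mathcal E_v$ contributes $O(\rho^{n-1}N^{1-n})$. For the second, use $\int_Z|y|^{1-n}dy\lesssim|Z|^{1/n}$ together with $|(G\setminus G')\cap B(x,N)|\lesssim N^{-n}$.

For the third term, $T_w$ has Fourier multiplier of modulus $N|\hat\chi(N\xi\cdot w)|$. Its square has integral $O(N/|\xi|)$ over $w\in S^{n-1}$. The multiplier of $F\mapsto F-F^\delta$ is $O(\min(1,\delta|\xi|))$. By Plancherel's theorem,
$$\int_{S^{n-1}}\|T_w(1_{G'}-f)\|_2^2\,dw\lesssim N\delta=N^{-2}.$$
Cauchy–Schwarz and polar coordinates complete the proof of (10).

If $v\in W$ and $\sup T_vf\le1/4$, then $\int_E\mathcal E_v\ge1/(4\rho)$. By (10), these $v$ have measure $O(\rho^n/N)$, which is at most $1/\rho$ for large $C_0$.

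Every other $v\in W$ satisfies $|v|<4m(w)$, where $m(w)=\sup_xT_wf(x)$. Rescaling by $4N$ gives $m\lesssim N\,K_{\delta/4N}(1_{G'/4N})$. By Theorem 1, these $v$ have measure $\lesssim\int m^n\lesssim(\log N)^{n-1}|G'|$. ∎

*Proof of Proposition 8.* Normalize $|E|=1$. For any $v_1,\dots,v_n$,
$$|E_{v_1}\cap\dots\cap E_{v_n}|^{n-1}\,|\det(v_1,\dots,v_n)|\le|E|^n=1. \tag{11}$$
For the standard basis this is the Loomis–Whitney inequality, because the projection of $E_{v_i}$ along $v_i$ has measure at most $|E|$. The general case follows by a linear change of variables.

Let $\rho_0=A^{C_2}$, with $C_2$ large in terms of $n$, and write $B_\rho=\{|v|\le\rho\}$.

**Claim.** *If $S'\subset S$ and $0<|S'|<\infty$, then after a volume-preserving linear change of coordinates, $|S'\cap B_{\rho_0}|\ge2|S'|/\rho_0$.*

Choose $v_0,\dots,v_n$ independently and uniformly in $S'$. By Jensen's inequality, $|E_{v_0}\cap\dots\cap E_{v_n}|$ has expectation at least $A^{-n-1}$. So it is at least $A^{-n-1}/2$ with probability at least $A^{-n-1}/2$. On this event, (11) bounds all $n+1$ determinants by $A^{O(1)}$.

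By symmetry, $|\det(v_1,\dots,v_n)|$ is the largest of them on at least a fraction $1/(n+1)$ of this event. Cramer's rule then places $v_0$ in $\{\sum_{i\ge1}c_iv_i:|c_i|\le1\}$. Fixing suitable $v_1,\dots,v_n$, we obtain a centred parallelepiped of volume at most $A^{O(1)}$ containing a fraction at least $A^{-O(1)}$ of $S'$. Mapping it to a cube proves the claim.

Now fix an integer $j_0\ge1$ and define $\rho_{j+1}=\rho_j^{C_1}$. It suffices to bound the measure $M$ of any $S_0\subset S$ with $2\le M<\infty$. Start with $S'=S_0$ and $G=E$. While $|S'|\ge M/2$, perform the following round.

1. Choose coordinates as in the claim, and put $m_j=|S'\cap B_{\rho_j}|$. Then $M/\rho_0\le m_j\le M$ for all $j$.
2. By pigeonholing, choose $j<j_0$ with $m_{j+1}\le\rho_0^{1/j_0}m_j$.
3. Apply Lemma 9 with $\rho=\rho_j$. Remove $G'$ from $G$, and remove $B_{\rho_{j+1}}$ from $S'$.

Each round removes measure at least $M/\rho_0$ from $S'$. So at most $\rho_0/2$ rounds precede any given round. By Lemma 9(a), each of them lowered $X_v1_G$ by at most $1/\rho_0$ for every surviving $v$. Hence at the start of a round, $X_v1_G\ge1/2$ on $E_v$ for all $v\in S'$.

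It follows that $S'\cap B_{\rho_j}\subset W$. Since $m_j\ge2/\rho_j$, Lemma 9(b) gives $m_j\lesssim(\log\rho_j)^{n-1}|G'|$. The measure removed from $S'$ in this round is therefore
$$m_{j+1}\lesssim_{j_0}A^{C_2/j_0}(\log A)^{n-1}|G'|.$$
The sets $G'$ from different rounds are disjoint subsets of $E$, and at least $M/2$ is removed from $S'$ in total. So $M\lesssim_{j_0}A^{C_2/j_0}(\log A)^{n-1}$. Take $j_0$ large. ∎

**Proof of Theorem 3.** Let $1<p<n$. The exponents satisfy $1<r<\infty$, $q=nr'$ and $\frac1q+\frac1r=\frac1p$.

For $w\in S^{n-1}$, let $u_w=X1_E(w,\cdot)$. Then $|E_{\lambda w}|=\int_{\{u_w\ge\lambda\}}u_w$, which is nonincreasing in $\lambda>0$. For $k\ge1$ put
$$\lambda_k(w)=\sup\{\lambda:|E_{\lambda w}|\ge2^{-k}|E|\}.$$
Proposition 8 and polar coordinates give $\int\lambda_k^n\,dw\lesssim_\varepsilon2^{\varepsilon k}|E|$. Moreover,
$$\int u_w^r=(r-1)\int_0^\infty\lambda^{r-2}|E_{\lambda w}|\,d\lambda\le\sum_{k\ge1}2^{1-k}|E|\,\lambda_k(w)^{r-1}.$$
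Take $r$-th roots term by term and apply Minkowski's inequality. For $\varepsilon<q/r$ this gives
$$\|X1_E\|_{L^q(L^r)}\lesssim\sum_{k\ge1}(2^{-k}|E|)^{1/r}(2^{\varepsilon k}|E|)^{1/q}\lesssim|E|^{1/p}.$$
Thus $X:L^{p,1}\to L^q(L^r)$ for all $1<p<n$, where we identify each $w^\perp$ measurably and isometrically with $\mathbb R^{n-1}$.

We now use the Lions–Peetre formula [Tr, §1.18.4]. For a Banach couple $(A_0,A_1)$, $1\le q_0,q_1<\infty$ and $\frac1q=\frac{1-\theta}{q_0}+\frac\theta{q_1}$, it states that
$$(L^{q_0}(A_0),L^{q_1}(A_1))_{\theta,q}=L^q\big((A_0,A_1)_{\theta,q}\big).$$
Since $1/q$ and $1/r$ are affine in $1/p$, we obtain $X:L^{p,q}\to L^q(L^{r,q})$. For $(n+1)/2\le p<n$ we have $p\le q\le r$, so $X:L^p\to L^q(L^r)$. Smaller $p$ follow by complex interpolation with the trivial bound $X:L^1\to L^\infty(L^1)$. ∎

## 7. Non-archimedean local fields

We prove Theorem 4 using the torsion-point embedding of [Ar, Sa], with multiplicities as in [Dh]. One logarithm is saved by using a coordinate as the parameter on each line.

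Put $d=n-1$, $N=q^k$ and $\Lambda=\mathcal O/\pi^k$. Let $v$ be the valuation with $v(\pi)=1$.

### The upper bound

For $f:\Lambda^d\times\Lambda\to[0,\infty)$ and $w\in\mathcal O^d$, let $r(w)=\max_b\sum_{s\in\Lambda}f(b+sw,s)$. After averaging over $\delta$-balls, permuting coordinates and scaling directions by units, it suffices to show
$$\int_{\mathcal O^d}r(w)^n\,dw\lesssim k^d\sum f^n. \tag{12}$$
Scale so that $\max f=N$, and round $f$ up to integers. The rounding increases $\sum f^n$ by a bounded factor. Now $r\le N^2$.

Lubin–Tate theory [LT] provides a formal group law $\oplus$ over $\mathcal O$ and power series $[a](T)=aT+\dots\in\mathcal O[[T]]$, for $a\in\mathcal O$, such that
$$[a]\oplus[b]=[a+b],\qquad[a]\circ[b]=[ab],\qquad[\pi](T)=\pi T+T^q .$$
It also provides a finite extension, with integers $\mathcal O'$ and maximal ideal $\mathfrak m$, and an element $\zeta\in\mathfrak m$ such that $s\mapsto\zeta_s=[s](\zeta)$ is a well-defined injection $\Lambda\to\mathfrak m$.

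A bar will denote reduction modulo $\mathfrak m$, and operations on vectors are coordinatewise. Since $(Z\oplus Z')-Z$ is $Z'$ times a unit,
$$\operatorname{ord}_T\big(\overline{[a]}-\overline{[a']}\big)=q^{v(a-a')}. \tag{13}$$

Call $G\in\mathcal O'[[T]][Z_1,\dots,Z_d]$ *admissible* if it vanishes to order at least $f(x,s)$ at $(\zeta_x,\zeta_s)$ for every $(x,s)$. This imposes at most $\sum f^n$ linear conditions. For admissible $G$, the series $G(\zeta_b\oplus[w](T),T)$ is divisible in $\mathcal O'[[T]]$ by $\prod_s(T-\zeta_s)^{f(b+sw,s)}$. Reducing modulo $\mathfrak m$ gives
$$\operatorname{ord}_T\overline{G([w](T),T)}\ge r(w)\qquad\text{for all }w\in\mathcal O^d. \tag{14}$$

Identify the digits $0,\dots,q-1$ with representatives of $\mathcal O/\pi$. For $i=\sum i_lq^l$, put $c_i=\sum i_l\pi^l$. Then $q^{v(c_i-c_{i'})}$ is the largest power of $q$ dividing $i-i'$. Fix $u\in\mathcal O^d$. For $\alpha\in\mathbb Z_{\ge0}^d$, put
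$$w_\alpha=u+(c_{\alpha_1},\dots,c_{\alpha_d}),\qquad G_\alpha=\prod_{j=1}^d\prod_{0\le i<\alpha_j}\big(Z_j-[u_j+c_i](T)\big).$$
Then $G_\beta([w_\alpha](T),T)=0$ unless $\beta\le\alpha$ coordinatewise. If $|\alpha|\le N^2$, then (13) gives
$$\operatorname{ord}_T\overline{G_\alpha([w_\alpha](T),T)}\le\sum_j\sum_{l=0}^{2k}q^l\lfloor\alpha_j/q^l\rfloor\le3k|\alpha|.$$

Let $\mathcal I=\{(\alpha,e)\in\mathbb Z_{\ge0}^{d}\times\mathbb Z_{\ge0}:e+3k|\alpha|<r(w_\alpha)\}$. We claim that $|\mathcal I|\le\sum f^n$. Otherwise there is an admissible
$$G=\sum_{(\alpha,e)\in\mathcal I}\gamma_{\alpha,e}T^eG_\alpha$$
with coefficients $\gamma_{\alpha,e}\in\mathcal O'$ not all in $\mathfrak m$. Choose $\alpha$ coordinatewise minimal such that some $\bar\gamma_{\alpha,e}\ne0$. In the reduction of $G([w_\alpha](T),T)$, only the terms with this $\alpha$ survive. Its order is therefore less than $r(w_\alpha)$, contradicting (14).

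Average over $u$. Each $w_\alpha$ is uniformly distributed in $\mathcal O^d$, so
$$\sum f^n\ge\int\#\{(\alpha,e):e+3k|\alpha|<r(w)\}\,dw\ge\int\frac{r(w)}2\Big(\frac{r(w)}{6kd}\Big)^ddw.$$
This proves (12). Applied to an indicator function, (12) also gives the density bound $\gtrsim k^{-d}$.

### Sharpness

We may assume that $k$ is large. Choose $m$ maximal with $5q^m\le k$. The residue classes modulo $\pi^l$, for $0\le l\le m$, form a rooted tree. A depth-first walk visits every leaf and returns to the root in at most $4q^m$ steps. Let it remain at the root afterwards, and let $t_j$ be any element of the class occupied at step $j$. Put
$$\Gamma(s)=\Big\{\sum_{0\le j<k}\epsilon_j\pi^j(s-t_j):\ \epsilon_j\text{ digits}\Big\}\subset\Lambda .$$
The set $\{(x,s):x\in\Gamma(s)^d\}$ contains a line in every direction $(w,1)$.

Fix $s$, and let $i\le4q^m$ be a step at which the walk occupies the leaf containing $s$. Then $t_{i+l}\equiv s\pmod{\pi^{m-l}}$ for $0\le l\le m$. So modulo $\pi^{i+m}$, an element of $\Gamma(s)$ is determined by $\epsilon_0,\dots,\epsilon_{i-1}$. Since $i+m\le k$, the set $\Gamma(s)$ has density at most $q^{-m}\lesssim1/k$.

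The union over coordinate permutations has density $O(k^{-d})$ and contains a line in every direction. Testing $K_\delta$ on its indicator gives $\|K_\delta\|_{n\to n}\gtrsim k^{d/n}$. This completes the proof of Theorem 4. ∎

## References

[Al] S. Alesker, *Non-commutative linear algebra and plurisubharmonic functions of quaternionic variables*, Bull. Sci. Math. 127 (2003).

[Alt] I. Altaf, *On the measure of neighborhoods of Kakeya and truncated Nikodym sets*, arXiv:2611.30622.

[Ar] B. Arsovski, *The $p$-adic Kakeya conjecture*, J. Amer. Math. Soc. 37 (2024).

[Bl] Z. Błocki, *Estimates for the complex Monge–Ampère operator*, Bull. Polish Acad. Sci. Math. 41 (1993).

[BT] E. Bedford and B. A. Taylor, *The Dirichlet problem for a complex Monge–Ampère equation*, Invent. Math. 37 (1976).

[Ch] M. Christ, *Estimates for the $k$-plane transform*, Indiana Univ. Math. J. 33 (1984).

[Co] A. Córdoba, *The Kakeya maximal function and the spherical summation multipliers*, Amer. J. Math. 99 (1977).

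[CYZ] X. Chen, L. Yan and Y. Zhong, *On the generalized Hausdorff dimension of Besicovitch sets*, arXiv:2304.03633.

[Dh] M. Dhar, *Maximal and $(m,\epsilon)$-Kakeya bounds over $\mathbb Z/N\mathbb Z$ for general $N$*, arXiv:2209.11443.

[Dr] S. W. Drury, *$L^p$ estimates for the X-ray transform*, Illinois J. Math. 27 (1983).

[FS] R. J. Fernández-Delgado and M. de la Salle, *A construction of Kakeya sets in arbitrary dimension*, arXiv:2607.14824.

[Ke] U. Keich, *On $L^p$ bounds for Kakeya maximal functions and the Minkowski dimension in $\mathbb R^2$*, Bull. London Math. Soc. 31 (1999).

[LT] J. Lubin and J. Tate, *Formal complex multiplication in local fields*, Ann. of Math. 81 (1965).

[ŁT] I. Łaba and T. Tao, *An x-ray transform estimate in $\mathbb R^n$*, Rev. Mat. Iberoamericana 17 (2001).

[MZ] X.-N. Ma and J. Zhu, *The Dirichlet problem for quaternionic Monge–Ampère equations on flat quaternionic quotients*, arXiv:2611.03214.

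[O1] OpenAI, *The Kakeya maximal conjecture in three dimensions*, preprint, September 2026, github.com/openai/math.

[O2] OpenAI, *Local smoothing for the Euclidean wave equation*, preprint, October 2026, github.com/openai/math.

[OS] D. Oberlin and E. M. Stein, *Mapping properties of the Radon transform*, Indiana Univ. Math. J. 31 (1982).

[Sa] A. Salvatore, *The Kakeya conjecture on local fields of positive characteristic*, arXiv:2202.11344.

[Saw] E. Sawyer, *Families of plane curves having translates in a set of measure zero*, Mathematika 34 (1987).

[Ta] T. Tao, *The Bochner–Riesz conjecture implies the restriction conjecture*, Duke Math. J. 96 (1999).

[Tr] H. Triebel, *Interpolation Theory, Function Spaces, Differential Operators*, North-Holland, 1978.

[Wa] X. Wang, *OpenAI's proof of the local smoothing conjecture: a harmonic analytic perspective*, arXiv:2611.30274.

[Wo] T. Wolff, *A mixed norm estimate for the X-ray transform*, Rev. Mat. Iberoamericana 14 (1998).

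[WZ] H. Wang and J. Zahl, *Volume estimates for unions of convex sets, and the Kakeya set conjecture in three dimensions*, arXiv:2502.17655.
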